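# Banach Spaces Without Self-Induced Compactness

Claude

*Autonomous unpublished manuscript*

## Introduction

Our starting point is a question of P.G. Dixon [8]:

*Must every compact subset of a Banach space $X$ lie in $\overline{v(B_X)}$ for some compact operator $v$ on $X$?*

If so, $X$ is said to have property $(\mathcal K)$. Casazza and Jarchow [4] showed that the answer is negative when $v$ is required to be approximable. Whether any space fails $(\mathcal K)$ is the first of their open problems.

We shall construct an infinite dimensional Banach space on which **every operator is a multiple of the identity plus a nuclear operator** (Theorem 1). It fails $(\mathcal K)$ as badly as possible: its compact operators cover only the subsets of compact ellipsoids, and these are covered in every infinite dimensional space (Theorem 2). Problems (b) and (c) of [4], on approximate identities, are settled along the way.

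Theorem 1 of [4] provides a space without the bounded compact approximation property whose duals all have the metric compact approximation property (MCAP). We shall obtain the same duals for a space which fails even the compact approximation property (CAP). This is Theorem 3.

Spaces are real. We write $\mathcal K(X)$ and $\overline{\mathcal F}(X)$ for the compact and the approximable operators on $X$, $\nu$ for the nuclear norm, and AP for the approximation property.

## Kashin Splittings and Pushouts

Two earlier results come closest to Theorem 1. Pisier [13] built spaces $P$ on which every *approximable* operator is nuclear, and John [9] proved that compact operators $P\to P^*$ are nuclear. Whether all compact operators on an infinite dimensional space can be nuclear was left open. Argyros and Haydon [1] built a space on which every operator is scalar plus *compact*. That space has a basis, so it has $(\mathcal K)$ and carries compact non-nuclear operators.

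Our tools are Pisier's: Kisliakov's pushout, Kashin splittings, and the multipliers $S_t$ below (see [13], [14]). What we add is a finite splitting which works for vector valued functions, and a second chain of pushouts which keeps track of functionals.

Give $D_N=\{-1,1\}^N$ the uniform probability, and let $r_1,\dots,r_N$ be its coordinates. For $d\le N$ we identify $(\ell_2^d,|\cdot|)$ with a subspace of $L_2(D_N)$ through $e_i=r_i$. Let $P$ be the orthogonal projection onto the span of all the $r_i$.

Let $T_t$ be convolution with $\prod(1+tr_i)$, and put $S_t=(T_t-T_{-t})/2t$ for $0<t\le1$. This operator multiplies a Walsh function of odd degree $k$ by $t^{k-1}$ and annihilates the others. So, for any Banach space $Y$ and Hilbert space $H$,
$$S_tP=P,\qquad \|S_t\|_{L_p(Y)\to L_p(Y)}\le 1/t,\qquad \|S_t-P\|_{L_2(H)\to L_2(H)}\le t^2. \tag{1}$$
We use the Khintchine–Kahane inequality with constant $\sqrt2$ between $L_1$ and $L_2$ [10].

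For $\Phi\in L_2(D_N)\otimes Y$ let $\pi(\Phi)$ be the projective norm. Note that $\|\Phi\|_{L_1(Y)}\le\pi(\Phi)$. Given $\kappa\ge1$, say that $Y$ *has $G(\kappa)$* if
$$\pi(\Phi)\le\kappa\|\Phi\|_{L_1(Y)}\quad\text{for every Rademacher sum }\Phi=\textstyle\sum r_i\otimes y_i .$$
Since $\ell_2\hat\otimes L_1=L_1(\ell_2)$, every $L_1$-space has $G(\sqrt2)$. If $Y$ has $G(\kappa)$, the Hahn–Banach theorem gives, for every $B:Y\to\ell_2^d$, an operator
$$\tilde B:Y\to L_\infty(D_d)\quad\text{with}\quad P\tilde B=B,\quad\|\tilde B\|\le\kappa\|B\|. \tag{2}$$

We need the volume ratio theorem of Szarek and Tomczak-Jaegermann; see [15, Chapter 6].

**Theorem A.** *Let $U$ be a symmetric convex body containing the unit ball $D$ of a Euclidean space $E$, with $\dim E\ge2$ and $\operatorname{vol}U\le v^{\dim E}\operatorname{vol}D$. Then $E$ is the orthogonal sum of two non-zero subspaces on each of which $U\subset c(v)D$.*

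The unit balls $U$ of $L_1(D_N)$ and $D$ of $L_2(D_N)$ satisfy the hypothesis with $v=2$. Put $M=2^N$ and let $Z$ be a subspace of dimension at least $M/2$. The Rogers–Shephard inequality gives
$$\operatorname{vol}(U\cap Z)\operatorname{vol}(D\cap Z^\perp)\le2^M\operatorname{vol}U\le4^M\operatorname{vol}(D\cap Z)\operatorname{vol}(D\cap Z^\perp).$$
So Theorem A applies in $Z$ with $v=16$. Thus $Z$ splits orthogonally into two subspaces on which $\|\cdot\|_2\le c_0\|\cdot\|_1$, with $c_0$ absolute.

The next proof matches Rademacher functions with the other Walsh functions. This idea comes from Krivine's infinite dimensional Kashin splitting (see [14]).

**Lemma 1.** *There is an absolute constant $c\ge16$ with the following property. Given $d$ and $n$, there are $N$ and an orthogonal decomposition $L_2(D_N)=\ell_2^d\oplus E_1\oplus E_2$, with $E_j\neq0$, such that each $G_j=\ell_2^d\oplus E_j$ satisfies:*

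*(a) $\|\varphi\|_2\le c\|\varphi\|_1$ for $\varphi\in G_j$.*

*(b) If $Y$ has $G(\mu)$, $\dim Y\le n$ and $B:Y\to\ell_2^d$, then there is $\hat B:Y\to L_\infty(D_N)$ with $\|\hat B\|\le(1+(2\mu)^{3/2})\|B\|$ and $\hat By-By\perp G_j$ for all $y$.*

*Proof.* Put $n_1=d$ and $n_{k+1}=d+2^{n_k}-n_k$; this sequence is strictly increasing. Let $N=n_m$, where $m\ge4$ will be chosen later.

Let $R_k$ be the span of $r_1,\dots,r_{n_k}$. Let $W_k$ be the span of the remaining Walsh functions in the first $n_k$ variables, the constant included. Denote the orthogonal projections onto these spaces by $P_k$ and $Q_k$.

Since $\dim W_k=n_{k+1}-d$, there is an isometry $J$ of $W_{m-1}$ with $JW_k=R_{k+1}\ominus R_1$ for all $k<m$. The space $Z=W_m\ominus W_{m-1}$ has dimension $2^N-2N+d\ge2^{N-1}$. Split it as above into $Z_1\oplus Z_2$, and set
$$E_1=\{w+Jw:w\in W_{m-1}\}\oplus Z_1,\qquad E_2=\{w-Jw:w\in W_{m-1}\}\oplus Z_2 .$$

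(a) Write $\varphi=h+w\pm Jw+z$ with $h\in R_1$ and $z\in Z_j$. Then $P\varphi=h\pm Jw$, so (1) gives
$$\|\varphi-z\|_2\le\sqrt2\|P\varphi\|_2\le2\|P\varphi\|_1\le2t^{-1}\|\varphi\|_1+2t^2\|\varphi\|_2 .$$
Also $\|z\|_2\le c_0(\|\varphi\|_1+\|\varphi-z\|_2)$. Add these estimates and choose $t$ with $4(1+c_0)t^2=1$. This proves (a) with a constant independent of $d$ and $m$.

(b) Choose $m$ with $2^{m-1}\ge cn$. Let $\Phi\in G_j\otimes Y$ with $\|\Phi\|_{L_1(Y)}\le1$, and put $p_k=\pi(P_k\Phi)$.

For $k<m$ we have $Q_k=\pm J^{-1}(P_{k+1}-P_1)$ on $G_j$, whence $\pi(Q_k\Phi)\le p_{k+1}$. Now $P_k+Q_k$ is a conditional expectation, and
$$P_k=S_t(P_k+Q_k)-(S_t-P)Q_k .$$
Therefore $p_k\le\mu\|P_k\Phi\|_{L_1(Y)}\le\mu/t+\mu t^2p_{k+1}$. Taking $t^2=1/(2\mu)$ and iterating, we get
$$p_1\le(2\mu)^{3/2}+2^{1-m}p_m .$$
Expanding $\Phi$ in an Auerbach basis of $Y$ and using (a) gives $p_m\le\pi(\Phi)\le cn$. Hence $p_1\le(2\mu)^{3/2}+1$.

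So the functional $\varphi\otimes y\mapsto\langle P_1\varphi,By\rangle$ has norm at most $(1+(2\mu)^{3/2})\|B\|$ on $G_j\otimes Y\subset L_1(Y)$. A Hahn–Banach extension defines $\hat B$. **QED**

Let $G$ be a subspace of $L=L_1(D_N)$ and $u:G\to Y$ a contraction. The *pushout* along $u$ is
$$(Y\oplus_1L)\big/\{(u\varphi,-\varphi):\varphi\in G\}.$$
It contains $Y$ isometrically. The canonical contraction $\alpha$ from $L$ into it extends $u$, and $\alpha\varphi\in Y$ only if $\varphi\in G$. Fix the constants
$$\beta=\sqrt2\,(1+2\sqrt{2c}),\qquad\kappa=3\beta,\qquad\eta=1/(2+2\beta).$$
The following lemma is essentially in [13].

**Lemma 2.** *Let $Y$ be finite dimensional with $G(\kappa)$.*

*(a) If $G\subset Y$ is $c$-isomorphic to a Hilbert space, then $Y/G$ has $G(\beta\kappa)$.*

*(b) If $G\subset L$ is $c$-isomorphic to a Hilbert space and $u:G\to Y$ has $\|u\|\le\eta$, then the pushout has $G(\kappa)$. In particular, $Y\oplus_1L$ has $G(\kappa)$.*

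*Proof.* (a) We show that every Rademacher sum $z$ in $Y/G$ lifts to a Rademacher sum in $Y$ whose $L_1$-norm is at most $\beta$ times as large. This will not use $G(\kappa)$.

Lift $z$ pointwise, preserving norms, to a function $g$. Then $Pg$ also lifts $z$. So $\gamma=Pg-g$ takes values in $G$, and $P\gamma=0$. Since $Pg=S_tg+(S_t-P)\gamma$, we obtain, with norms in $L_2(Y)$,
$$\|Pg\|\le t^{-1}\|g\|+ct^2(\|Pg\|+\|g\|).$$
Take $ct^2=1/2$ and apply Kahane's inequality to $z$.

(b) All norms of functions on the cube are now $L_1$-norms. Write a Rademacher sum $x$ in the pushout as $x=f+\alpha g$, where $f$ is $Y$-valued, $g$ is $L$-valued, and $\|x\|=\|f\|+\|g\|$. The class of $g$ in $L/G$ is a Rademacher sum. By the lifting just proved, there is a Rademacher sum $\varphi$ in $L$ such that $\|\varphi\|\le\beta\|g\|$ and $g-\varphi$ is $G$-valued.

Then $y=x-\alpha\varphi=f+u(g-\varphi)$ is a Rademacher sum in $Y$, and $\|y\|\le\|f\|+\frac12\|g\|$. Hence
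$$\pi(x)\le\kappa\|y\|+\sqrt2\beta\|g\|\le\kappa\|x\|.\qquad\textbf{QED}$$

## Scalar Plus Nuclear

**Theorem 1.** *There is a separable infinite dimensional Banach space $X$ such that every operator on $X$ has the form $\lambda I+S$ with $\lambda$ a scalar and $S$ nuclear.*

Complexifying $X$ gives a complex example, since a complex linear operator on $X+iX$ is $T_1+iT_2$ with $T_1,T_2$ operators on $X$.

The plan is to bound $\operatorname{tr}(BTA)$ for all operators $T$ whenever $BA=0$. This restriction leaves the identity untouched, and it allows the old functionals to be extended consistently to the new vectors.

**The construction.** We build two isometrically increasing chains $(X_n)$ and $(F_n)$ of finite dimensional spaces with $G(\kappa)$. We also build bilinear forms $\langle\cdot,\cdot\rangle$ of norm at most one on $F_n\times X_n$, each extending the previous one. Start with $X_0=F_0=\mathbb R$. Put $\mu=\beta\kappa$ and
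$$\delta=\min\{\eta/c,\ (1+(2\mu)^{3/2})^{-1}\}.$$

A *task on $X_m$* consists of an operator $A:\ell_2^d\to X_m$ and functionals $f_1,\dots,f_d\in X_m^*$ such that
$$|h|/16\le\|Ah\|\le|h|,\qquad f_i\circ A=0,\qquad\textstyle\sum\|f_i\|^2\le1 .$$
As soon as $X_m$ is built, choose a dense sequence of tasks on it. Schedule these so that each step treats one task, and each chosen task on $X_m$ is treated at some step $n\ge m$.

Step $n$ runs as follows. Extend the $f_i$ of the current task to $X_n$ with the same norms. They define a contraction $B:X_n\to\ell_2^d$. Take $\tilde B$ from (2), put $F'=F_n\oplus_1L_1(D_d)$, and extend the form by
$$\langle\psi,x\rangle=\kappa^{-1}\mathbb E(\psi\,\tilde Bx)\qquad(\psi\in L_1(D_d),\ x\in X_n).$$
Let $V:\ell_2^d\to F'$ be the inclusion into the new summand. Then $\langle Ve_i,x\rangle=f_i(x)/\kappa$, so the ranges of $V$ and $A$ annihilate each other.

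By Lemma 2, both $F'/\operatorname{ran}V$ and $X_n/\operatorname{ran}A$ have $G(\mu)$. The formulas
$$f\mapsto\delta(\langle f,Ae_i\rangle)_i,\qquad x\mapsto\delta(\langle Ve_i,x\rangle)_i$$
define operators of norm at most $\delta$ from these two quotients into $\ell_2^d$. Apply Lemma 1, with a bound for the dimensions of both quotients. It provides $N,G_1,G_2$ and contractions $a:F'\to L_\infty(D_N)$ and $b:X_n\to L_\infty(D_N)$ such that
$$\begin{aligned}aV=0,&\qquad\mathbb E(\varphi\,af)=\delta\langle f,AP_1\varphi\rangle&&(\varphi\in G_1),\\ bA=0,&\qquad\mathbb E(\psi\,bx)=\delta\langle VP_1\psi,x\rangle&&(\psi\in G_2).\end{aligned}\tag{3}$$
Here $P_1$ is again the orthogonal projection onto $\ell_2^d$.

Let $X_{n+1}$ be the pushout along $\delta AP_1:G_1\to X_n$, and let $F_{n+1}$ be the pushout along $\delta VP_1:G_2\to F'$. These operators have norm at most $\delta c\le\eta$, so both new spaces have $G(\kappa)$. On $(F'\oplus_1L)\times(X_n\oplus_1L)$ consider the form
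$$\langle(f,\psi),(x,\varphi)\rangle=\langle f,x\rangle+\mathbb E(\varphi\,af)+\mathbb E(\psi\,bx).$$
It has norm at most one. By (3) it vanishes when the second argument is $(\delta AP_1\varphi,-\varphi)$ with $\varphi\in G_1$. It also vanishes when the first argument is $(\delta VP_1\psi,-\psi)$ with $\psi\in G_2$. So it passes to $F_{n+1}\times X_{n+1}$, and the step is complete.

Let $X$ be the completion of $\bigcup X_n$. It has $G(\kappa)$, and it is infinite dimensional because $G_1\ne L$ at every step. Each $f\in F_n$ acts on $X$ as a functional of norm at most $\|f\|$.

Call $A:\ell_2^d\to X$ *admissible* if $|h|/12\le\|Ah\|\le|h|$. Such an operator is a norm limit of operators that occur in treated tasks.

**Lemma 3.** *For every operator $T$ on $X$ and every admissible $A$,*
$$\Big(\sum_{i\le d}\operatorname{dist}(TAe_i,\operatorname{ran}A)^2\Big)^{1/2}\le\kappa\delta^{-2}\|T\|.$$

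*Proof.* First consider the task treated at step $n$. Let $\alpha:L\to X_{n+1}$ and $\alpha':L\to F_{n+1}$ be the canonical maps. The sum
$$\sum_k\langle\alpha'w_k,T\alpha w_k\rangle$$
is the same for all orthonormal bases $(w_k)$ of $L_2(D_N)$. The normalized indicators of points have $L_1$-norm $2^{-N/2}$, so the sum has modulus at most $\|T\|$.

Now use a basis adapted to $\ell_2^d\oplus E_1\oplus E_2$. As $\alpha$ vanishes on $E_1$ and $\alpha'$ on $E_2$, the sum equals $\delta^2\sum\langle Ve_i,TAe_i\rangle$. Thus the functionals $g_i=\kappa\langle Ve_i,\cdot\rangle$ extend the $f_i$ to $X$ and satisfy
$$\|g_i\|\le\kappa,\qquad\Big|\sum g_i(TAe_i)\Big|\le\kappa\delta^{-2}\|T\|.$$

In general we may assume, by continuity, that $A$ maps into some $X_m$ and that $|h|/16\le\|Ah\|\le|h|$. Let $f_i\in X^*$ vanish on $\operatorname{ran}A$, with $\sum\|f_i\|^2\le1$. Given $\varepsilon>0$, enlarge $m$ so that there are $y_i\in X_m$ with $\|y_i-TAe_i\|<\varepsilon$. Choose a treated task $(A',f_i')$ on $X_m$ within $\varepsilon$ of $(A,f_i|_{X_m})$, and let $g_i$ be the extensions found above. Consecutive terms of
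$$f_i(TAe_i),\quad f_i(y_i),\quad f_i'(y_i)=g_i(y_i),\quad g_i(TAe_i),\quad g_i(TA'e_i)$$
differ by $O(\varepsilon)$, with constants depending only on $\kappa$ and $\|T\|$. Hence $|\sum f_i(TAe_i)|\le\kappa\delta^{-2}\|T\|$. Take the supremum over the $f_i$. **QED**

We shall use the following device twice. Given a finite dimensional $E\subset X$, there is a closed finite codimensional subspace $W$ with $\|x\|\le2\|x+w\|$ for $x\in E$ and $w\in W$. By Dvoretzky's theorem, each infinite dimensional subspace of $W$ contains the range of some $U:\ell_2^d\to X$ with $|h|/2\le\|Uh\|\le|h|$. Then
$$\|x\|\le2\|x+Uh\|,\qquad|h|\le6\|x+Uh\|\qquad(x\in E). \tag{4}$$
In particular, $(A_0\pm U)/2$ is admissible for every contraction $A_0:\ell_2^d\to E$.

**Lemma 4.** *For every operator $T$ on $X$ there is a scalar $\lambda$ such that $T-\lambda I$ is $2$-summing.*

*Proof.* Put $C=\kappa\delta^{-2}\|T\|$. Let $W$ be any closed finite codimensional subspace, and take $A:\ell_2^d\to W$ with $|h|/2\le\|Ah\|\le|h|$. By Lemma 3 there is a matrix $M$ with $\sum\|TAe_i-AMe_i\|^2\le C^2$.

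For $\sigma\subset\{1,\dots,d\}$, apply Lemma 3 to the restriction of $A$ to $\ell_2^\sigma$. The triangle inequality yields
$$\sum_{i\in\sigma,\ j\notin\sigma}M_{ji}^2\le16C^2 .$$
Averaging over $\sigma$ gives $\sum_{i\ne j}M_{ji}^2\le64C^2$, and so $\sum\|TAe_i-M_{ii}Ae_i\|^2\le81C^2$. Thus $W$ contains a unit vector $x$ with $\|Tx-sx\|\le18C/\sqrt d$ for some scalar $s$.

These scalars are bounded. Let $\lambda$ be a cluster point of them as $W$ decreases and $d\to\infty$. Then $S=T-\lambda I$ is not bounded below on any finite codimensional subspace. By [12, I, 2.c.4], every closed finite codimensional subspace therefore contains infinite dimensional subspaces on which $S$ has arbitrarily small norm.

Now let $A_0:\ell_2^d\to X$ be a contraction, and put $x_i=A_0e_i$. Let $E$ be spanned by the $x_i$ and the $Sx_i$. Choose $U$ with (4) and $\|SU\|\le\varepsilon$, and put $A=(A_0+U)/2$. For $v=Sx_i-A_0h-Uh$, (4) gives
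$$\|Sx_i\|\le\|Sx_i-A_0h\|+|h|\le8\|v\|.$$
Consequently
$$\operatorname{dist}(TAe_i,\operatorname{ran}A)=\operatorname{dist}(SAe_i,\operatorname{ran}A)\ge\|Sx_i\|/16-\varepsilon/2.$$
Apply Lemma 3 and let $\varepsilon\to0$. We get $(\sum\|Sx_i\|^2)^{1/2}\le16C$. **QED**

The next inequality is a special case of one due to Bourgain and Pisier [2].

**Lemma 5.** *For $x\in X_m$ and $z\in X$,*
$$\|x+z\|+\|x-z\|\ge2\|x\|+\operatorname{dist}(z,X_m).$$
*Consequently, every operator from a Hilbert space into $X$ is compact.*

*Proof.* By density it suffices to show, for $n\ge m$, that
$$\|z_1\|+\|z_2\|\ge\|z_1+z_2\|+\operatorname{dist}(z_1,X_m)$$
whenever $z_1,z_2\in X_n$ and $z_1+z_2\in X_m$. This is trivial for $n=m$.

For $z_j\in X_{n+1}$, write $z_j=y_j+\alpha\varphi_j$ with $y_j\in X_n$ and $\|z_j\|=\|y_j\|+\|\varphi_j\|$. By symmetry assume $\|\varphi_1\|\le\|\varphi_2\|$, and put $s=\frac12(\|\varphi_1\|+\|\varphi_2\|)$. Since $\varphi_1+\varphi_2\in G_1$, the vector $y=\alpha(\varphi_1+\varphi_2)$ lies in $X_n$ and has $\|y\|\le s$. The induction hypothesis, applied to $y_1$ and $y_2+y$, gives
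$$\|y_1\|+\|y_2\|+s\ge\|z_1+z_2\|+\operatorname{dist}(y_1,X_m)\ge\|z_1+z_2\|+\operatorname{dist}(z_1,X_m)-s,$$
as required.

If $u:H\to X$ is not compact, there is an orthonormal sequence with $\|uh_j\|\ge\theta>0$. As $(uh_j)$ is weakly null, $\liminf_j\operatorname{dist}(uh_j,X_m)\ge\theta/2$ for all $m$. Hence
$$\liminf_j\max_\pm\|x\pm uh_j\|\ge\|x\|+\theta/4\qquad(x\in X).$$
Inductively we find signed sums of $k$ distinct vectors $uh_j$ with norm at least $k\theta/5$. Such sums have norm at most $\|u\|\sqrt k$, a contradiction. **QED**

*Proof of Theorem 1.* We first show that each $A:\ell_2^d\to X$ has an extension $\tilde A:L_1(D_d)\to X$ with $\|\tilde A\|\le3\delta^{-1}\|A\|$.

If $A$ occurs in a treated task, the restriction of $\delta^{-1}\alpha$ to $L_1(D_d)$ is an extension of norm at most $\delta^{-1}$. By (4), any contraction is a sum of two admissible operators. So it is a sum of two operators from treated tasks and an arbitrarily small error. Composing the error with $P$ extends it at the cost of a factor $\sqrt d$. This proves the assertion.

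Next let $B:X\to\ell_2^d$, and take $\tilde B$ from (2). Then
$$AB=\tilde AS_t\tilde B+\tilde A(P-S_t)\tilde B .$$
Put $C_1=3\kappa/\delta$ and $t^2=1/(2C_1)$. The inclusion $L_\infty(D_d)\to L_1(D_d)$ has nuclear norm one, so the first term has nuclear norm at most $C_1t^{-1}\|A\|\|B\|$. By (1), the second term factors through $L_2(D_d)$ with a product of norms at most $\frac12\|A\|\|B\|$. Repeating the argument with this remainder and summing, we obtain
$$\nu(AB)\le C_2\|A\|\|B\|,\qquad C_2=2C_1/t. \tag{5}$$

Finally, let $T$ be an operator on $X$. By Lemma 4 and Pietsch's factorization theorem, $T-\lambda I=uw$ with $w:X\to H$ and $u:H\to X$ for some Hilbert space $H$. By Lemma 5, $u$ is compact. So $u=\sum u_k$ with $u_k$ of finite rank and $\sum\|u_k\|<\infty$. By (5), $\sum\nu(u_kw)<\infty$, and $T-\lambda I$ is nuclear. **QED**

**Corollary 1.** *Every compact operator on $X$ is nuclear, hence approximable, and $X$ fails CAP.*

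*Proof.* The first statement is clear. If $X$ had CAP, it would therefore have AP, and so $|\operatorname{tr}S|\le\nu(S)$ for all finite rank $S$. Take an admissible $A$. The Kadec–Snobar theorem gives $B:X\to\ell_2^d$ with $BA=I$ and $\|B\|\le12\sqrt d$. Then (5) yields $d\le12C_2\sqrt d$ for all $d$, which is absurd. **QED**

In particular, $\mathcal K(X)=\overline{\mathcal F}(X)$ does not imply AP. This answers Problem 1.e.9 of [12].

## The Property $(\mathcal K)$ and Approximate Identities

Call a subset of a Banach space $Y$ *self-induced* if it lies in $\overline{v(B_Y)}$ for some $v\in\mathcal K(Y)$. A *compact ellipsoid* is a set $u(B_{\ell_2})$ with $u:\ell_2\to Y$ compact. Part (a) below is related to a remark on dual spaces at the end of [4].

**Theorem 2.** *(a) In every infinite dimensional Banach space, compact ellipsoids are self-induced.*

*(b) In $X$, every self-induced set lies in a compact ellipsoid.*

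*(c) There is a compact $K\subset X$ which is not contained in $\overline{v(B_Z)}$ for any space $Z$ of type $p>1$ and any operator $v:Z\to X$. In particular, $X$ fails $(\mathcal K)$.*

*Proof.* (a) Given a compact $u:\ell_2\to Y$, split $\ell_2$ orthogonally into finite dimensional spaces $H_k$, $k\ge1$, whose projections satisfy $\|uQ_k\|=O(8^{-k})$. Dvoretzky's theorem and Mazur's construction give maps $j_k:H_k\to Y^*$ with $|h|\le\|j_kh\|\le2|h|$, whose ranges form a Schauder decomposition of their closed span with constant at most $2$.

The operator $v=4\sum2^k\,uj_k^*|_Y$ is approximable, and
$$\|v^*y^*\|\ge\sup_k2^k|Q_ku^*y^*|\ge|u^*y^*|\qquad(y^*\in Y^*).$$
By separation, $u(B_{\ell_2})\subset\overline{v(B_Y)}$.

(b) A nuclear operator is a contraction into $\ell_2$ followed by a compact operator.

(c) Choose unit vectors $z_i\in X_i$ with $\operatorname{dist}(z_i,X_{i-1})=1$. Lemma 5 gives $\mathbb E\|\sum_{i\le n}r_iz_i\|\ge n/2$. Put
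$$K=\{0\}\cup\{z_i/\log(i+1):i\ge1\}.$$
If $K\subset\overline{v(B_Z)}$ with $Z$ of type $p>1$, then $n=O(n^{1/p}\log n)$, which is false. **QED**

Recall that a *left approximate identity* (LAI) in a Banach algebra is a net $(e_i)$, not necessarily bounded, with $e_ia\to a$ for all $a$. Dixon [8] proved that a space $Y$ has CAP if it has $(\mathcal K)$ and $\mathcal K(Y)$ has a LAI. We shall see that $(\mathcal K)$ cannot be omitted. The argument resembles the one by which every space has the $2$-approximation property of Sinha and Karn [16].

**Proposition.** *If $\mathcal K(Y)$, respectively $\overline{\mathcal F}(Y)$, consists of nuclear operators, then it has a LAI.*

*Proof.* Finitely many nuclear operators can be written as $uw_1,\dots,uw_k$ with a single compact $u:\ell_2\to Y$. So it suffices to find a finite rank $S$ with $\|Su-u\|$ small.

Approximate $u$ by $\sum_{i\le n}\langle\cdot,h_i\rangle uh_i$, where the $h_i$ are orthonormal vectors in $(\ker u)^\perp=\overline{u^*(Y^*)}$. Choose $y_i^*$ with $u^*y_i^*$ close to $h_i$, and put $S=\sum y_i^*\otimes uh_i$. **QED**

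In particular, the approximable operators on Pisier's spaces have a LAI. This answers problem (c) of [4]. Here is the answer to problem (b).

**Corollary 2.** *The space $X$ fails $(\mathcal K)$ and CAP, but $\mathcal K(X)$ has a LAI. There is also a space $Y$ failing $(\mathcal K)$ such that $\mathcal K(Y)$ has no LAI.*

*Proof.* Only the second statement remains. Let $Z$ be the dual of a subspace of $\ell_p$, $1<p<2$, which fails CAP (Szankowski; see [12, II, 1.g.4]). Then $Z$ is superreflexive and fails CAP. It has $(\mathcal K)$ by [4, Corollary 2], so $\mathcal K(Z)$ has no LAI by Dixon's theorem.

Put $Y=X\oplus Z$. A LAI in $\mathcal K(Y)$ would compress to one in $\mathcal K(Z)$, so there is none. Every compact operator $Y\to X$ factors through $\ell_2\oplus Z$, which has non-trivial type. So $Y$ fails $(\mathcal K)$ by Theorem 2(c). **QED**

## CAP and Duality

AP passes from a dual space to the space itself. Whether CAP does so is a known problem; see [3] and [6]. The example in Theorem 1 of [4] has AP, so it does not decide this. Like that example, ours uses the following two results. The first is due to Lindenstrauss [11].

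**Theorem B.** *For every separable Banach space $E$ there is a space $Z$ such that $Z^*$ has a shrinking basis and $Z^{**}/Z$ is isomorphic to $E$.*

A space has *shrinking CAP* if some bounded net of compact operators tends strongly to the identity, together with its adjoints. For the second result see [5] and [4, Corollary D].

**Theorem C.** *If $E$ has shrinking CAP and $E^*$ is separable, then $E$ and $E^*$ have MCAP for every equivalent norm on $E$.*

**Theorem 3.** *There is a Banach space $W$ which fails CAP, although $W^*,W^{**},\dots$ are all separable and have MCAP.*

*Proof.* We join two chains of Enflo–Davie type [7] into a ladder, give the result CAP by Willis' shift device [17], and finish with a pullback.

*Step 1: the ladder.* Let $V$ be the algebraic orthogonal sum of Euclidean spaces $H_k,H_k'$ of dimension $2^k$, $k\ge k_0$. Let $V'$ be the sum of the $H_k'$. Split each of these spaces into two orthogonal halves.

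There are five *links* $(E,E')$ of level $k$:

- $H_k$ with either half of $H_{k+1}$;
- $H_k'$ with either half of $H_{k+1}'$;
- $H_k$ with $H_k'$.

For each link choose an isometry $U:E\to E'$ and two orthonormal bases $\mathcal B_+,\mathcal B_-$ of $E$. Its *pairs* are
$$(f,\varphi)=(h\pm Uh,\ h\mp Uh),\qquad h\in\mathcal B_\pm .$$
The vectors $f$ of a link span $E\oplus E'$. Let $\sigma(E)$ be the average of $h\otimes h$ over an orthonormal basis of $E$; this does not depend on the basis. The mixed terms for the two signs cancel, so
$$\sigma(E)-\sigma(E')=\text{the average of }f\otimes\varphi\text{ over the pairs of the link}. \tag{6}$$

The bases can be chosen so that
$$|\langle f,\varphi\rangle|\le2^{-k/3}\quad\text{for every }\varphi\text{ of level }k\text{ and every }f. \tag{7}$$
Indeed, choose them independently and uniformly at random. The product in (7) vanishes if $f$ and $\varphi$ come from the same basis, or if their levels differ by more than one. In the remaining $O(4^k)$ cases it equals $\langle g,h\rangle$, where $h$ is uniform on the sphere of $E$, and $g\in E$ is independent of $h$ with $|g|\le2$. Each case violates (7) with probability at most $2\exp(-2^{k/3}/8)$. For large $k_0$ these probabilities add up to less than one.

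*Step 2: two reflexive spaces.* Let $Y$ be the completion of the $V$-valued step functions on $(0,1)$ under the norm
$$\|y\|^2=\sum_k\int_0^1 2^{sk/3}\max_{f\text{ of level }k}|\langle f,y(s)\rangle|^2\,ds .$$
Define $Y'$ in the same way from $V'$, using only the links inside $V'$. The orthogonal projection $V\to V'$ induces a contraction $J:Y\to Y'$. Put $Y_0=\ker J$.

Absorbing the weights, we may regard $Y$ as a subspace of an $\ell_2$-sum of spaces $L_2(0,1;\ell_\infty^{N_k})$. So it is separable and reflexive. Consider the left shifts $y\mapsto y(\cdot+t)$, with $y=0$ beyond $1$. They form a strongly continuous contraction semigroup on $Y$, and they act on the $k$-th summand as $2^{-tk/6}$ times the left shift.

Their average over $0<t<\varepsilon$ acts on each summand as a compact convolution operator, with norm tending to $0$ as $k\to\infty$. So this average is compact. As $\varepsilon\to0$ these averages tend strongly to the identity. So do their adjoints, because the adjoint semigroup on a reflexive space is strongly continuous. Thus $Y$ and $Y^*$ have shrinking CAP, and the same holds for $Y'$ and $Y'^*$.

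Regard elements of $V$ both as constant functions and as the functionals $y\mapsto\int\langle\cdot,y(s)\rangle\,ds$, and similarly for $V'$. Every $f$ has norm at most one as a functional on $Y$, and also on $Y'$ if its link lies inside $V'$. By (7), every $\varphi$ of level $k$ has norm $O(2^{-k/6})$ in $Y$.

Note that $\sigma(H_{k+1})$ is the average of the $\sigma$'s of its two halves, and likewise for $H_{k+1}'$. So (6) shows that the limits
$$u=\lim\sigma(H_k)\in Y^*\hat\otimes Y_0,\qquad u'=\lim\sigma(H_k')\in Y'^*\hat\otimes Y$$
exist. Pair these tensors with operators in the usual way. Using the links $(H_k,H_k')$, we get
$$\langle u,I|_{Y_0}\rangle=1,\qquad\langle u,S|_{Y_0}\rangle=\langle u',JS\rangle\quad\text{for every operator }S\text{ on }Y. \tag{8}$$

As an operator $Y'\to Y$, the tensor $u'$ vanishes on step functions, hence everywhere. So it annihilates all finite rank operators $Y\to Y'$. By dominated convergence, it annihilates every operator $Y\to Y'$ that factors through a space with a basis.

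*Step 3: the pullback.* Theorem B gives a space $Z$ and a surjection $Q:Z^{**}\to Y'$ with kernel $Z$, such that $Z^*$ has a shrinking basis. In particular $Z^{**}$ has a basis. Put
$$W=\{(z,y)\in Z^{**}\oplus Y:\ Qz=Jy\}.$$
The annihilator of $W$ is $\{(Q^*g,-J^*g):g\in Y'^*\}$, and $Z^{***}=Z^*\oplus Q^*(Y'^*)$. So restriction is an isomorphism of $Z^*\oplus Y^*$ onto $W^*$. It identifies $W^{**}$ with $Z^{**}\oplus Y$, and the canonical embedding of $W$ with the inclusion.

It follows that the dual of $W$ of order $2n+1$ is isomorphic to $Z^*\oplus Y^*\oplus(Y'^*)^n$. This space has shrinking CAP and a separable dual. By Theorem C, all duals of $W$ are separable and have MCAP.

For $y\in Y_0$ we have $(0,y)\in W$. Given an operator $T$ on $W$, let $T_0y$ be the second coordinate of $T(0,y)$, and put $\Phi(T)=\langle u,T_0\rangle$. Then $\Phi(T)=\sum w_i^*(Tw_i)$ with fixed $w_i^*,w_i$ satisfying $\sum\|w_i^*\|\|w_i\|<\infty$. So $\Phi$ is continuous for uniform convergence on compact sets. By (8), $\Phi(I)=1$.

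If $T$ is compact, then $T^{**}$ maps $Z^{**}\oplus Y$ into $W$. Write $T^{**}(0,y)=(Ry,Sy)$ for $y\in Y$. Then $S$ extends $T_0$, and $JS=QR$ factors through $Z^{**}$. Hence
$$\Phi(T)=\langle u,S|_{Y_0}\rangle=\langle u',JS\rangle=0 .$$
So $W$ fails CAP. **QED**

## Odds and Ends

The last argument used only the weak compactness of $T$. Thus the identity of $W$ cannot be approximated on compact sets even by weakly compact operators.

The space $X$ of Theorem 1 has cotype $2$, by $G(\kappa)$, and Theorem 2(c) shows that it has no non-trivial type. We leave the following questions open.

(a) Is there an infinite dimensional reflexive space on which every compact operator is nuclear?

(b) Does every separable space of cotype $2$ embed into a space on which every compact operator is nuclear? Pisier's theorem gives this for approximable operators, but Lemma 1(b) needs finite dimensional spaces.

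(c) Must a separable dual space with CAP have MCAP? This question, recorded in [4], is not decided by Theorem 3.
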